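# The density of states of the Anderson model is smooth at every coupling

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the integrated density of states of the Anderson model on $\mathbb Z^d$ with uniformly distributed potential is $C^\infty$ on $\mathbb R$, in every dimension and at every nonzero coupling. This answers a 1984 question of Simon. The result holds for every single-site density of bounded variation with finite moments, and the averaged Green function decays faster than any power, uniformly down to the real axis. For Gaussian disorder we obtain analyticity and exponential decay. No localization is assumed.

## 1. Results

On $\ell^2(\mathbb Z^d)$ let
$$H=\Delta+V,\qquad (\Delta\psi)_x=\sum_{y\sim x}\psi_y ,$$
where the $V_x$ are i.i.d. with density $\rho$. The coupling constant is absorbed into $\rho$, and $|x|$ is the $\ell^1$ norm. The integrated density of states and the averaged Green function are
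$$\mathcal N(E)=\mathbb E\langle\delta_0,1_{(-\infty,E]}(H)\delta_0\rangle,\qquad \bar G(x;z)=\mathbb E\langle\delta_x,(H-z)^{-1}\delta_0\rangle .$$
Simon [2, Problem 12C] asked whether $\mathcal N$ is $C^\infty$ at all couplings, in particular through the mobility edge. The basic case is Anderson's: $V_x$ uniform on $[-\lambda,\lambda]$.

**Previous results.**

- For bounded $\rho$, $\mathcal N$ is Lipschitz (Wegner [3]).
- Smoothness at all couplings is known for $d=1$ (Simon–Taylor [4], Campanino–Klein [5]) and on strips [6].
- For $d\ge2$, smoothness or analyticity is known at large disorder, or at large energy for certain analytic densities [7, 8, 9]. See [10] for a recent extension and overview.
- At energies with exponential localization, $\mathcal N$ is nearly as smooth as $\rho$ (Dolai–Krishna–Mallick [11]).
- All couplings can be treated for the Cauchy law and for convolutions with it [12, 13].

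For uniform or Gaussian disorder at weak coupling in $d\ge2$, I know of no earlier proof even that $\mathcal N'$ is continuous in the bulk. Fast decay of $\bar G(x;E+i0)$ at weak coupling was singled out as an open problem in [14, §3.2]. The weak-coupling results of [15, 16], for continuum models, need a coupling-dependent cutoff on $\operatorname{Im}z$ or on time.

**Assumption (A).** The density $\rho$ is lower semicontinuous, has all moments finite, and for some $\beta>0$ and all $0<\varepsilon<1$ satisfies
$$\int\Big(\rho(v)-\inf_{|v'-v|\le\varepsilon}\rho(v')\Big)dv\le C\varepsilon^\beta .$$
This covers, in their lower semicontinuous versions, all densities of bounded variation with finite moments and all compactly supported piecewise Hölder densities. In particular it covers the uniform law on $[-\lambda,\lambda]$ for every $\lambda>0$.

**Theorem 1.** *Let $d\ge1$ and assume (A). Then $\mathcal N\in C^\infty(\mathbb R)$. For all $j,N\ge0$ and $E_0<\infty$ there is $C$ such that*
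$$|\partial_z^j\bar G(x;E+i\eta)|\le C(1+|x|)^{-N}\qquad(x\in\mathbb Z^d,\ |E|\le E_0,\ 0<\eta\le1).\tag{1}$$
*If $\rho$ has compact support, then also $\|\mathbb E\,e^{-itH}\|\le C_N(1+|t|)^{-N}$ for every $N$.*

**Theorem 2.** *Let $d\ge1$ and let $V_x$ be centered Gaussian with any variance $\lambda^2>0$. There are $c,C>0$ such that $\bar G(x;\cdot)$ extends holomorphically to $\operatorname{Im}z>-c$, where $|\bar G(x;z)|\le Ce^{-c|x|}$. In particular $\mathcal N$ is real analytic. Moreover $|\mathbb E\langle\delta_x,e^{-itH}\delta_0\rangle|\le Ce^{-c|t|}$.*

For compactly supported $\rho$, analyticity necessarily fails at the spectral edges. The constants depend on $\rho$, and no claim is made about the spectral type of $H$.

**Method.** We start from the idea of Bally, Bavouzet and Messaoud [1]. One integrates by parts with a weight that vanishes at the singularities of the density, so that there are no boundary terms. Where that weight degenerates, one uses other independent variables.

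Applied to all sites at once, this produces a divergence term that grows with the volume. The main new step (Section 4) adds bounded operators to the weighted derivative. They cancel the divergence exactly, while the commutator with $H$ stays positive on approximate solutions of $H\psi=E\psi$. The construction was suggested by Löwner's theory of monotone matrix functions [17] and by the volume-versus-boundary argument in Wegner's lower bound [3].

We conclude with the differential inequality of Mourre and Jensen–Mourre–Perry [18, 19]. Mourre theory on the probability space was used perturbatively, with a different conjugate operator, by Duerinckx and Shirley [16].

## 2. The weighted calculus

### Coordinates

Choose $(v,y)$ uniformly in $\{0<y<\rho(v)\}$. Let $I$ be the component of the open set $\{\rho>y\}$ containing $v$; it is bounded. If $|I|>2$, cut it into equal pieces of length in $(1,2]$ and replace $I$ by the piece containing $v$. Given $I=(m-\ell,m+\ell)$, the point $v$ is uniform on $I$.

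If $|I|\le\varepsilon<1$, then $\inf_{|v'-v|\le\varepsilon}\rho(v')\le y$. So (A) gives $\mathbb P(|I|\le\varepsilon)\le C\varepsilon^\beta$. We may therefore write
$$V_x=m_x+\ell_x\tanh\theta_x ,$$
where the triples $\omega_x=(m_x,\ell_x,\theta_x)$ are i.i.d. and:

- $\theta_x$ has density $p(\theta)=\frac12\cosh^{-2}\theta$ and is independent of $(m_x,\ell_x)$;
- $m_x$ has all moments finite;
- $0<\ell_x\le1$, and $\mathbb E\,\ell_x^{-\alpha}<\infty$ for some $\alpha\in(0,\frac12]$.

Then $\partial_{\theta_x}=w_x\partial_{V_x}$, where
$$w_x=\ell_x\cosh^{-2}\theta_x=\frac{\ell_x^2-(V_x-m_x)^2}{\ell_x}\le1,\qquad \mathbb E\,w_x^{-\alpha}<\infty .$$
This is a weight of the type used in [1], taken with exponent one.

**Conventions.** Until the proof of Theorem 1 in Section 6, we work on a sufficiently large discrete torus $\Lambda$, assume that $m_x$ is bounded, and take $|E|\le E_0$. Constants may depend on $d,E_0,\alpha$, on upper bounds for $\mathbb E\,\ell_x^{-\alpha}$ and the moments of $m_x$, and on the integers $K,j$ below. They never depend on $\Lambda$ or on $\|m_x\|_\infty$. Inner products are antilinear in the first argument.

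### Shifts

For $X\subset\Lambda$, let $L^2_X$ be the $L^2$ space of $(\omega_x)_{x\in X}$. Let $\tau_s$ add $s$ to every $\theta_x$ with $x\in X$, and put
$$J_s=\prod_{x\in X}\frac{p(\theta_x-s)}{p(\theta_x)},\qquad S_s\varphi=\varphi\circ\tau_s .$$
Then
$$S_s^*\varphi=J_s\cdot(\varphi\circ\tau_{-s}),\qquad e^{-2|X||s|}\le J_s\le e^{2|X||s|}.\tag{2}$$
The operators $U_s=J_{-s}^{1/2}S_s$ form a unitary group with skew-adjoint generator
$$D_X=\sum_{x\in X}(\partial_{\theta_x}-\tanh\theta_x).$$
The subtraction formula for $\tanh$ gives, for $x\in X$,
$$V_x\circ\tau_s-V_x\circ\tau_{-s}=\sinh(2s)\sqrt{(w_x\circ\tau_s)(w_x\circ\tau_{-s})}.\tag{3}$$

Call a bounded operator $T$ *smooth* if $s\mapsto U_sTU_{-s}$ is $C^\infty$ in norm, and write $T'$ for the derivative at $0$. Smooth operators form a $*$-algebra closed under taking inverses, and $T\mapsto T'$ is a derivation. Examples are:

- multiplication by a bounded function with bounded $\theta$-derivatives of all orders;
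- rank-one operators formed from two such functions;
- $U_s$ and $S_s$.

Note that $V_x'=w_x$. We identify an operator $T$ on $L^2_X$ with $T\otimes1$ on $L_\Lambda^2$; this does not change $T'$.

## 3. Repairing the degeneracy of the weight

We use a quantitative form of the familiar fact that a solution is determined by its values on two adjacent layers (compare [20]).

Fix $K\ge1$, a site $x$ and a signed coordinate vector $\mathbf e$. Put
$$\Gamma_k=\{x+k\mathbf e+y:\ y\perp\mathbf e,\ |y|\le k\},\qquad \Gamma=\bigcup_{k=0}^{2K-1}\Gamma_k .$$
Let $\Gamma^\circ$ be the set of sites of $\Gamma$ all of whose neighbors lie in $\Gamma$. Define
$$Z=1+\max_{y\in\Gamma}|m_y|,\qquad X_i=\sum_{y\in\Gamma_{2i}\cup\Gamma_{2i+1}}w_y^{-1},\qquad W_x=Z^{-4K}\sum_{i=0}^{K-1}X_i^{-1}.$$

**Lemma 3.**

*(a) For every $\psi$, with $g=(H-E)\psi$,*
$$W_x|\psi_x|^2\le C\sum_{y\in\Gamma}w_y|\psi_y|^2+C\sum_{y\in\Gamma^\circ}|g_y|^2 .$$

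*(b) $\mathbb E\,W_x^{-\alpha K/2}\le C$.*

*(c) $W_x\circ\tau_r\ge e^{-2|r|}W_x$, and every $\theta$-derivative of $\log W_x$ of positive order is bounded by a constant.*

*Proof.* (a) Let $M_k$ be the maximum of $|\psi|$ on $\Gamma_k\cup\Gamma_{k+1}$, and let $g_*$ be the maximum of $|g|$ on $\Gamma^\circ$. If $y\in\Gamma_k$ and $k\le2K-3$, then $y+\mathbf e\in\Gamma^\circ$. Solving the equation at $y+\mathbf e$ for $\psi_y$ gives $M_k\le CZM_{k+1}+g_*$. Hence
$$|\psi_x|\le CZ^{2K}(M_{2i}+g_*)\qquad(0\le i<K).$$
Now use $M_{2i}^2\le X_i\sum_\Gamma w_y|\psi_y|^2$ and $X_i\ge1$, and sum over $i$.

(b) The $X_i$ are independent, $\mathbb EX_i^\alpha\le C$, and
$$\Big(\sum_iX_i^{-1}\Big)^{-1}\le\min_iX_i\le\prod_iX_i^{1/K}.$$
So the left side has a bounded moment of order $\alpha K$. Since $Z$ has all moments, Cauchy–Schwarz gives (b).

(c) The first claim follows from the same inequality for each $w_y$. For the second, consider positive functions $\varphi$ each of whose $\theta$-derivatives is bounded by a constant times $\varphi$. This class contains the $w_y$ and is closed under sums and reciprocals. Finally, $Z$ does not depend on $\theta$. ∎

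## 4. The block inequality

Fix an integer $K_0\ge4/\alpha$. For an integer $L\ge(2d+4)K_0$ put
$$B=\{|x|\le L\},\quad B^\circ=\{|x|<L\},\quad \partial B=\{L-4K_0<|x|\le L\},\quad n=|B| .$$
In this section shifts act on $X=B$. Constants $C$ are independent of $L$, whereas $C_L$ may depend on it.

For $\psi=(\psi_x)_{x\in B}$ with $\psi_x\in L^2_B$, the residual $g_x=((H-E)\psi)_x$ is defined for $x\in B^\circ$. Set
$$f=\sum_{x\in B}w_x|\psi_x|^2,\qquad F_\partial=\mathbb E\sum_{x\in\partial B}w_x|\psi_x|^2,\qquad \mathcal G=\mathbb E\sum_{x\in B^\circ}|g_x|^2 .$$

**Proposition 4.** *There are $\kappa>0$ and a smooth bounded skew-adjoint operator $b$ on $L^2_B$ such that*
$$(\kappa D_B+b)1=0\tag{4}$$
*and, for all $\psi$ and $|E|\le E_0$,*
$$\sum_{x\in B}\big\langle\psi_x,(\kappa w_x+[b,V_x])\psi_x\big\rangle\ \ge\ \tfrac14\mathbb Ef-CF_\partial-C_L\mathcal G .\tag{5}$$

It is essential that the coefficient of $F_\partial$ does not depend on $L$.

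*Proof.* Write $F(r)=\mathbb E[f\circ\tau_r]=\mathbb E[fJ_r]$, so that $F(0)=\mathbb Ef$.

**Step 1: jump operators.** For a function $v\ge0$ that is bounded together with all its $\theta$-derivatives, and for $s>0$, define
$$T_{v,s}=\tfrac12\big(S_{-s}^*\,v\,S_s-S_s^*\,v\,S_{-s}\big).$$
This operator is smooth and skew-adjoint. Writing $\varphi^\pm=\varphi\circ\tau_{\pm s}$, direct expansion gives
$$\langle\psi_x,[T_{v,s},V_x]\psi_x\rangle=\mathbb E\big[v\,(V_x^+-V_x^-)\operatorname{Re}(\overline{\psi_x^-}\psi_x^+)\big].$$
By (3) and the arithmetic–geometric mean inequality,
$$\sum_{x\in B}\langle\psi_x,[T_{v,s},V_x]\psi_x\rangle\le\tfrac12\sinh(2s)\,\mathbb E\big[f\,(S_s^*v+S_{-s}^*v)\big].\tag{6}$$

**Step 2: a positive commutator.** Put $\sigma=1/n$ and
$$u_1(r)=\big(\coth\max(|r|,\sigma)-\coth1\big)_+,\qquad u_2(r)=3(2-|r|)_+^2 ,$$
$$u=\int(u_1+u_2)(r)J_r\,dr,\qquad \kappa=\sup u,\qquad v=\kappa-u\ge0 .$$
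For a small $h>0$, to be chosen last, let
$$b_0=\int_\sigma^1\frac{T_{1,s}}{\sinh^2s}\,ds+\frac{T_{v,h}}{\sinh2h}.$$
The integral is a strong integral. It is smooth because the derivative bounds for $T_{1,s}$ are uniform in $s\in[\sigma,1]$.

We have $\|S_{\pm h}^*v-v\|_\infty\le C_Lh$. So (6) yields
$$\begin{aligned}q_0&:=\sum_{x\in B}\langle\psi_x,(\kappa w_x-[b_0,V_x])\psi_x\rangle\\&\ \ge\int\big(u_1+u_2-1_{\sigma<|r|<1}\coth|r|\big)F(r)\,dr-C_LhF(0).\end{aligned}$$
Almost everywhere, the bracket equals $1_{|r|<\sigma}\coth\sigma+u_2-1_{|r|<1}\coth1$. For $|r|<1$ we have $u_2\ge3>2\coth1$. For $|r|<\sigma$, (2) gives $F(r)\ge e^{-2}F(0)$. Since $\sigma\coth\sigma\ge1$,
$$q_0\ge(2e^{-2}-C_Lh)F(0)+\tfrac12\int u_2F\,dr .\tag{7}$$

**Step 3: cancelling the divergence.** Let $\xi=(\kappa D_B-b_0)1$. This is a real function of $\theta$, bounded with all its derivatives, and $\mathbb E\xi=0$.

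Since $T_{v,s}1=\frac12(S_{-s}^*v-S_s^*v)$, the integral in $b_0$ contributes $-\frac12\int u_1'J_r\,dr$ to $\xi$. Next,
$$S_h^*v=\kappa J_h-\int(u_1+u_2)(r-h)J_r\,dr,\qquad \partial_hJ_h|_{h=0}=-2D_B1 .$$
So the other term of $b_0$ contributes
$$\frac{S_h^*v-S_{-h}^*v}{2\sinh2h}=-\kappa D_B1+\tfrac12\int(u_1'+u_2')J_r\,dr+O_L(h).$$
Therefore
$$\xi=\tfrac12\int u_2'(r)J_r\,dr+\xi_1,\qquad\|\xi_1\|_\infty\le C_Lh .\tag{8}$$

Define
$$P=|1\rangle\langle\xi|-|\xi\rangle\langle1|,\qquad b=P-b_0 .$$
Then $P1=-\xi$, which proves (4). Let $\tilde\omega$ be an independent copy of $\omega$, and let a tilde denote evaluation at $\tilde\omega$. Expanding the rank-two commutator gives
$$q_1:=\sum_{x\in B}\langle\psi_x,[P,V_x]\psi_x\rangle=2\operatorname{Re}\mathbb E\big[\xi(\omega)Q(\omega,\tilde\omega)\big],$$
where
$$Q(\omega,\tilde\omega)=\sum_{x\in B}(V_x-\tilde V_x)\,\psi_x\overline{\tilde\psi_x}.$$
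The left side of (5) is $q_0+q_1$. By (8),
$$|q_1|\le\int|u_2'(r)|\,\big|\mathbb E\,Q(\tau_r\omega,\tilde\omega)\big|\,dr+C_Lh\,\mathbb E|Q| .\tag{9}$$

**Step 4: $Q$ is a boundary term.** For $x\in B^\circ$ substitute $(V_x-E)\psi_x=g_x-\sum_{y\sim x}\psi_y$, and do the same at $\tilde\omega$. Edges inside $B^\circ$ cancel, leaving
$$\begin{aligned}Q={}&\sum_{x\in B^\circ}\big(g_x\overline{\tilde\psi_x}-\psi_x\overline{\tilde g_x}\big)+\sum_{|x|=L}(V_x-\tilde V_x)\psi_x\overline{\tilde\psi_x}\\&-\sum_{\substack{x\in B^\circ,\ |y|=L\\ y\sim x}}\big(\psi_y\overline{\tilde\psi_x}-\psi_x\overline{\tilde\psi_y}\big).\end{aligned}\tag{10}$$

For every $x\in B$ we can choose $\mathbf e$ so that the cone $\Gamma$ of Section 3, with $K=K_0$, lies in $B$. If $|x|\le L-4K_0$, any direction works. Otherwise some coordinate has $|x_i|\ge2K_0$, and we take the direction that decreases $|x_i|$. Then $|x+k\mathbf e+y|\le|x|-k+|y|\le|x|$ throughout the cone. In both cases $\Gamma^\circ\subset B^\circ$.

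For $|r|\le2$ put
$$a_x(r)=\mathbb E\big[(1+|m_x|)\,|\psi_x\circ\tau_r|\big].$$
Lemma 3(b),(c) and $\alpha K_0\ge4$ give $\mathbb E[Z^2/(W_x\circ\tau_r)]\le C$. So, by Cauchy–Schwarz,
$$a_x(r)^2\le C\,\mathbb E\big[(W_x|\psi_x|^2)\circ\tau_r\big].$$
Now apply Lemma 3(a). Each site belongs to at most $C$ cones, and the cones with $|x|\ge L-1$ lie in $\partial B$. Using (2) for the residuals, we obtain
$$\sum_{x\in B}a_x(r)^2\le CF(r)+C_L\mathcal G,\qquad\sum_{x\in B,\ |x|\ge L-1}a_x(0)^2\le C(F_\partial+\mathcal G).\tag{11}$$

We have $|V_x-\tilde V_x|\le2(1+|m_x|)(1+|\tilde m_x|)$. After this bound, the expectation of the absolute value of each product in (10) factorizes, by independence. Using (11), $F(r)\le C_LF(0)$ and $F_\partial\le F(0)$, we get
$$\big|\mathbb E\,Q(\tau_r\omega,\tilde\omega)\big|\le C\sqrt{F(r)F_\partial}+C_L\sqrt{\mathcal G\,(F(0)+\mathcal G)} .\tag{12}$$
The definition of $Q$ and (11) also give $\mathbb E|Q|\le C_L(F(0)+\mathcal G)$.

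Finally, $|u_2'|^2=12u_2$, so
$$C|u_2'|\sqrt{F(r)F_\partial}\le\tfrac12u_2F(r)+6C^2F_\partial .$$
Inserting these bounds in (9),
$$|q_1|\le\tfrac12\int u_2F\,dr+CF_\partial+\big(\tfrac1{100}+C_Lh\big)F(0)+C_L\mathcal G .$$
Combine this with (7). Since $2e^{-2}>0.27$, a sufficiently small $h$ gives (5). ∎

## 5. Integration by parts without a divergence term

We have $|\partial B|/|B|\to0$ as $L\to\infty$. Fix $L$ once and for all so that $n/4-C|\partial B|\ge1$, with $C$ from (5).

Regard $H$ as an operator on $\mathcal H=\ell^2(\Lambda)\otimes L^2_\Lambda$, and put $\Omega_x=\delta_x\otimes1$. Matrix elements between the vectors $\Omega_x$ are disorder averages. Let $b_y$ be the translate of $b$ to $B+y$. For smooth operators $T$ on $\mathcal H$, with the shift acting on all of $\Lambda$, define
$$\mathcal LT=\kappa n\,T'+\sum_{y\in\Lambda}[b_y,T].$$
This is a derivation, and it commutes with taking adjoints.

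**Proposition 5.**

*(a) $\langle\Omega_x,(\mathcal LT)\Omega_0\rangle=0$ for every smooth $T$.*

*(b) For all $\psi\in\mathcal H$,*
$$\langle\psi,(\mathcal LH)\psi\rangle\ge\mathbb E\sum_xw_x|\psi_x|^2-C\|(H-E)\psi\|^2.$$

*(c) $\|\mathcal L^kH\|\le C_k$ for every $k\ge1$.*

*Proof.* (a) Let $A=\kappa nD_\Lambda+\sum_yb_y$. Every site lies in $n$ translates of $B$, so (4) gives
$$A1=\sum_y(\kappa D_{B+y}+b_y)1=0 .$$
Differentiating $\langle U_{-s}\Omega_x,TU_{-s}\Omega_0\rangle$ at $s=0$ and using $b_y^*=-b_y$, we find
$$\langle\Omega_x,(\mathcal LT)\Omega_0\rangle=-\langle A\Omega_x,T\Omega_0\rangle-\langle\Omega_x,TA\Omega_0\rangle=0 .$$

(b) We have $\mathcal L\Delta=0$. Thus $\mathcal LH$ is diagonal in $x$, with entries
$$\mathcal LV_x=\sum_{y:\,x\in B+y}(\kappa w_x+[b_y,V_x]).$$
Apply (5) in $B+y$ with the outside variables fixed. Integrate over those variables and sum over $y$.

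(c) The operator $\mathcal LV_x$ acts only on variables within distance $2L$ of $x$. Its norm and the norms of its derivatives are bounded by constants. Indeed, $m_x$ commutes with $b_0$, while $[P,m_x]$ is a sum of rank-one operators formed from $1,\xi,m_x,m_x\xi$. So only $\mathbb E\,m_x^2$ enters, and not $\|m_x\|_\infty$.

If $T$ acts only on variables in $X$, then at most $n|X|$ of the commutators $[b_y,T]$ are nonzero, and each acts on at most $|X|+n$ sites. Induction gives $\|\mathcal L^kV_x\|\le C_k$. ∎

## 6. Resolvent bounds and proof of Theorem 1

**Proposition 6.** *For every $j\ge0$, all sufficiently large tori, and $z=E+i\eta$ with $0<\eta\le1$,*
$$|\langle\Omega_x,(H-z)^{-j-1}\Omega_0\rangle|\le C\eta^{-1/2}.$$

*Proof.* Choose $K$ with $\alpha K\ge16(j+1)(j+2)$. Define $W_x$ as in Section 3 with this $K$ and with one fixed direction for all $x$.

**Step 1: absorption where the weight is small.** Let $\chi:\mathbb R\to[0,1]$ be smooth, equal to $1$ on $(-\infty,0]$ and to $0$ on $[1,\infty)$. For $0<\gamma\le1$, let $\Theta$ be multiplication by
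$$\Theta_x=\chi(\log(W_x/\gamma)).$$
By Lemma 3(c) and the proof of Proposition 5(c), $\|\mathcal L^k\Theta\|\le C_k$ uniformly in $\gamma$. By Lemma 3(b),
$$\mathbb E\,\Theta_0\le C\gamma^{\alpha K/2}.\tag{13}$$
Since $W_x\ge\gamma(1-\Theta_x)$, Lemma 3(a) and Proposition 5(b) imply
$$\mathcal LH\ge c\gamma-C\Theta-C(H-E)^2 .\tag{14}$$

**Step 2: deformation.** Put $Y=H-i\Theta$, $N=j+2$ and
$$Y_\varepsilon=\sum_{k=0}^N\frac{(-i\varepsilon)^k}{k!}\mathcal L^kY=H-i\Theta-i\varepsilon\mathcal LH-\varepsilon\mathcal L\Theta+O(\varepsilon^2).$$
Let $\varphi=(Y_\varepsilon-z)\psi$. Since $\mathcal L\Theta$ is self-adjoint,
$$\|\psi\|\|\varphi\|\ge-\operatorname{Im}\langle\psi,\varphi\rangle\ge\langle\psi,(\eta+\Theta+\varepsilon\mathcal LH-C\varepsilon^2)\psi\rangle .$$
Also $(H-E)\psi=\varphi+i(\eta+\Theta)\psi+O(\varepsilon)\psi$, so
$$\|(H-E)\psi\|^2\le C\|\varphi\|^2+C\langle\psi,(\eta+\Theta+\varepsilon^2)\psi\rangle .$$
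Combine these two inequalities with (14). For $0\le\varepsilon\le\varepsilon_0:=c_1\gamma$, with $c_1$ a small constant, we get
$$c(\eta+\gamma\varepsilon)\|\psi\|^2\le\|\psi\|\|\varphi\|+C\|\varphi\|^2 .$$
Hence $\|\psi\|\le C(\eta+\gamma\varepsilon)^{-1}\|\varphi\|$. The operator $Y_0-z$ is invertible. By continuity in $\varepsilon$, so is $Y_\varepsilon-z$, and its inverse $R_\varepsilon$ satisfies
$$\|R_\varepsilon\|\le\frac C{\eta+\gamma\varepsilon}\qquad(0\le\varepsilon\le\varepsilon_0).\tag{15}$$

The definition of $Y_\varepsilon$ gives
$$(\partial_\varepsilon+i\mathcal L)Y_\varepsilon=\frac{i(-i\varepsilon)^N}{N!}\mathcal L^{N+1}Y .$$
Both $\partial_\varepsilon$ and $\mathcal L$ are derivations. Proposition 5(a), applied to $R_\varepsilon^{j+1}$, therefore shows
$$\begin{aligned}\big|\partial_\varepsilon\langle\Omega_x,R_\varepsilon^{j+1}\Omega_0\rangle\big|&=\big|\langle\Omega_x,(\partial_\varepsilon+i\mathcal L)(R_\varepsilon^{j+1})\,\Omega_0\rangle\big|\\&\le(j+1)\|R_\varepsilon\|^{j+2}\,\frac{\varepsilon^N}{N!}\|\mathcal L^{N+1}Y\| .\end{aligned}\tag{16}$$
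By (15), this is at most $C\gamma^{-j-2}$. Integrating from $0$ to $\varepsilon_0$, and using (15) at $\varepsilon_0$, we obtain
$$|\langle\Omega_x,(Y-z)^{-j-1}\Omega_0\rangle|\le C\gamma^{-2j-2}.\tag{17}$$

**Step 3: removing the absorption.** Translation invariance gives, for $k\ge1$,
$$\|\Theta(H-z)^{-k}\Omega_0\|^2=\mathbb E\Big[\Theta_0^2\sum_y|(H-z)^{-k}(0,y)|^2\Big]\le\eta^{-2k}\,\mathbb E\,\Theta_0 .$$
Moreover $\|(Y-z)^{-1}\|\le\eta^{-1}$, and
$$(Y-z)^{-j-1}-(H-z)^{-j-1}=i\sum_{k=1}^{j+1}(Y-z)^{-(j+2-k)}\,\Theta\,(H-z)^{-k}.$$
With (13) and (17) this yields
$$|\langle\Omega_x,(H-z)^{-j-1}\Omega_0\rangle|\le C\gamma^{-2j-2}+C\eta^{-j-2}\gamma^{\alpha K/4}.$$
Take $\gamma=\eta^{1/(4j+4)}$. The first term is $C\eta^{-1/2}$, and the second is bounded by our choice of $K$. ∎

**Proof of Theorem 1.** Let the side of the torus tend to infinity, truncating $m_x$ at a level that also tends to infinity. By our conventions, the constant in Proposition 6 is uniform along this sequence. The operators converge to $H$ on finitely supported vectors, which form a core. So their resolvents converge strongly, and dominated convergence gives
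$$|\partial_z^j\bar G(x;E+i\eta)|\le C_j\eta^{-1/2}\qquad\text{for every }j .$$
Integrating the bound for $j+1$ from $E+i$ down to $E+i\eta$ proves (1) with $N=0$.

For spatial decay, the Dyson expansion in $\Delta$ gives
$$|e^{-itH}(x,0)|\le\min\Big(1,\sum_{k\ge|x|}\frac{(2d|t|)^k}{k!}\Big)\le\min\big(1,e^{6d|t|-|x|}\big).$$
Insert this into $(H-z)^{-1}=i\int_0^\infty e^{itz}e^{-itH}dt$ and split the integral at $t=|x|/(12d)$. For $x\ne0$ and $\eta\ge\eta_0:=|x|^{-1/2}$, each $z$-derivative of $\bar G$ is then $O(e^{-c|x|^{1/2}})$. For $\eta<\eta_0$, Taylor-expand $\partial_z^j\bar G$ about $E+i\eta_0$ with a remainder of order $2N$. By the case already proved, the remainder is $O(\eta_0^{2N})=O(|x|^{-N})$. This proves (1).

All derivatives of $\bar G(x;\cdot)$ therefore extend continuously to $\mathbb R$. By Stieltjes inversion, the real measure $\mathbb E\langle\delta_x,1_{dE}(H)\delta_0\rangle$ has the $C^\infty$ density
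$$\nu_x(E)=\pi^{-1}\operatorname{Im}\bar G(x;E+i0).$$
In particular $\mathcal N'=\nu_0$ is smooth.

If $\rho$ has compact support, all the $\nu_x$ are supported in one compact interval. Integration by parts in $\int e^{-itE}\nu_x(E)\,dE$, together with (1), bounds the kernel of the convolution operator $\mathbb E\,e^{-itH}$ by $C_N(1+|t|)^{-N}(1+|x|)^{-d-1}$. Summing over $x$ completes the proof. ∎

## 7. Gaussian disorder

Now $V_x=\lambda\theta_x$, where $\lambda>0$ and $p$ is the standard normal density. Thus $w_x=\lambda$ and $D_X=\sum_X(\partial_{\theta_x}-\theta_x/2)$. We keep the other definitions, and Section 3 is not needed. Constants may depend on $\lambda$ but **not on $E\in\mathbb R$**. Inequalities are asserted for $\psi_x$ in the domain of $\theta_x$.

**Step 1: the block inequality.** Let $\bar\theta=n^{-1}\sum_B\theta_x$. Then $J_r=\exp(nr\bar\theta-nr^2/2)$ is unbounded, so we insert cutoffs. For large $t_0$, choose smooth functions $\zeta,\varrho$ of $\bar\theta$, with values in $[0,1]$, such that:

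- $\zeta$ has compact support and equals $1$ on $|\bar\theta|\le t_0+1$;
- $\varrho=0$ on $|\bar\theta|\le t_0-1$, $\varrho=1$ on $|\bar\theta|\ge t_0$, and $|\varrho'|\le2$.

Keep $\sigma$ and $u_2$, and set
$$u_1(r)=\Big(\frac1{\max(|r|,\sigma)}-1\Big)_+,\qquad u=\varrho+\int(u_1+u_2)(r)\,S_r^*\zeta\,dr,$$
$$\kappa=\sup u,\qquad v=\kappa-u,\qquad b_0=\int_\sigma^1\frac{T_{\zeta,s}}{s^2}\,ds+\frac{T_{v,h}}{2h}.$$
Define $\xi,P,b$ as before. The function $u$ is bounded with all its derivatives. For the Gaussian density,
$$T_{v,s}=\tfrac12e^{ns^2/2}\,(U_svU_s-U_{-s}vU_{-s}),\qquad[U_s,\theta_x]=sU_s .$$
The function $\xi$ and its derivatives grow at most exponentially. Hence $b$ preserves the domain of each $\theta_x$, and both $b$ and $[b,\theta_x]$ are bounded and smooth. Since $v\ge0$, the same formulas give
$$\frac{[T_{v,h},V_x]}{2h}\le\frac\lambda2e^{nh^2/2}\,(U_hvU_{-h}+U_{-h}vU_h)=\lambda v+O_{L,t_0}(h).$$

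Put $F(r)=\mathbb E[\zeta\cdot f\circ\tau_r]$. Inequality (6) holds for $T_{\zeta,s}$ with $2s$ in place of $\sinh2s$. So the computation leading to (7) gives
$$q_0\ge\mathbb E[\varrho f]+\frac1\sigma\int_{-\sigma}^\sigma F\,dr+\frac12\int u_2F\,dr-C_{L,t_0}h\,\mathbb Ef .$$
If $|r|\le\sigma$ and $|\bar\theta|\le t_0$, then $S_r^*\zeta+S_{-r}^*\zeta=J_r+J_{-r}\ge1$. So the first two terms sum to at least $\mathbb Ef$.

The computation leading to (8) gives $\xi=\frac12\int u_2'\,S_r^*\zeta\,dr+\xi_1$, where
$$\xi_1\to\tfrac12(\varrho'-n\bar\theta\varrho)\quad\text{in }L^4\text{ as }h\to0 .$$
The contribution of $\xi_1$ to $|q_1|$ is at most $C\|\xi_1\|_4\,\mathbb Ef$. Its coefficient is as small as we wish if $t_0$ is large and then $h$ is small.

For the remaining part of $q_1$, use (10) and $|V_x-\tilde V_x|\le\lambda(1+|\theta_x|)(1+|\tilde\theta_x|)$. For $|r|\le2$, Cauchy–Schwarz gives the following replacements for (11):
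$$\sum_{x\in B}\Big(\mathbb E\big[\zeta\cdot\big((1+|\theta_x|)|\psi_x|\big)\circ\tau_r\big]\Big)^2\le CF(r),\qquad\sum_{x\in\partial B}\Big(\mathbb E\big[(1+|\theta_x|)|\psi_x|\big]\Big)^2\le CF_\partial .$$
Since $S_r^*\zeta\le C_{L,t_0}$, it follows that
$$\big|\mathbb E[\zeta(\omega)Q(\tau_r\omega,\tilde\omega)]\big|\le C\sqrt{F(r)F_\partial}+C_{L,t_0}\sqrt{\mathcal G\,\mathbb Ef}.$$
Using $|u_2'|^2=12u_2$ as before, we obtain (4) and (5), with $\frac12$ in place of $\frac14$, for all $E\in\mathbb R$.

**Step 2: making $b$ analytic.** Call $T$ *entire* if $T(s)=U_sTU_{-s}$ extends to an entire operator-valued function. Define entire vectors similarly, using $U_s\varphi$. Polynomials are entire vectors.

Let $\hat b$ be the average of $U_sbU_{-s}$ over a centered Gaussian $s$ of small variance. Then $[\hat b,\theta_x]$ is the corresponding average for $[b,\theta_x]$. Both averages are entire. As the variance tends to $0$, they converge in norm to $b$ and $[b,\theta_x]$.

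Put $\hat\xi=(\kappa D_B+\hat b)1=(\hat b-b)1$. It is real and has mean zero. The identity $\theta_x\hat b1=\hat b\theta_x-[\hat b,\theta_x]1$ shows that $\hat\xi$ and $\theta_x\hat\xi$ are entire vectors that tend to $0$. Replace $b$ by
$$\hat b+|1\rangle\langle\hat\xi|-|\hat\xi\rangle\langle1| .$$
For small variance, (4) and (5) hold, and now $b$ and all the $[b,V_x]$ are entire. Fix $L$ and define $\mathcal L$ as in Section 5. Proposition 5(a),(b) hold with the same proofs.

We claim that
$$\|\mathcal L^kH\|\le(Ck)^k\qquad(k\ge1).\tag{18}$$
This is the usual counting argument from quantum spin systems. Starting from $\mathcal LV_x$, expand each further application of $\mathcal L$ into one derivative term and commutator terms. Every term acts on at most $Ck$ sites, so it produces at most $Ck$ nonzero commutators.

Measure terms by $\sup_{|s|\le r}\|T(s)\|$, with $s$ complex. Start at $r=1$ and decrease $r$ by $1/k$ at each step. A commutator costs a factor $C$, and by Cauchy's estimate the derivative costs a factor $Ck$. So each step multiplies the sum of the norms by at most $Ck$. This proves (18).

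**Step 3: proof of Theorem 2.** We carry out an analytic deformation in the spirit of [21]. Repeat Step 2 of the proof of Proposition 6 with $\Theta=0$, $\gamma=1$, $j=0$ and arbitrary $N$. By (18), the $O(\varepsilon^2)$ term is uniform in $N$ for small $\varepsilon$. So (15) holds with $C$ and $\varepsilon_0$ independent of $N$, $E$ and $\Lambda$.

Although $H$ is unbounded, $U_sHU_{-s}=H+\lambda s$, and the $b_y$ preserve its domain with bounded commutators. Thus $R_\varepsilon$ is smooth, $\mathcal LR_\varepsilon=-R_\varepsilon(\mathcal LY_\varepsilon)R_\varepsilon$, and (16) remains valid.

Decrease $\varepsilon_0$ if necessary. By (18), the right side of (16) tends to $0$ uniformly in $\varepsilon\le\varepsilon_0$ as $N\to\infty$ at fixed $\eta$. Hence, for $0<\operatorname{Im}z\le1$,
$$\langle\Omega_x,(H-z)^{-1}\Omega_0\rangle=\langle\Omega_x,(H_*-z)^{-1}\Omega_0\rangle,\qquad H_*=H+\sum_{k\ge1}\frac{(-i\varepsilon_0)^k}{k!}\mathcal L^kH,$$
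and $\|(H_*-z)^{-1}\|\le C/\varepsilon_0$.

A Neumann series continues the right side to $\operatorname{Im}z>-c$, with a bound independent of $x$ and $\Lambda$. By Vitali's theorem, $\bar G(x;\cdot)$ has a bounded continuation to the same half-plane. For $\operatorname{Im}z\ge4d$, expansion in $\Delta$ gives $|\bar G(x;z)|\le2^{-|x|}$. The three-lines theorem now yields $|\bar G(x;z)|\le Ce^{-c|x|}$ on $\operatorname{Im}z>-c$, after decreasing $c$.

The density
$$\nu_x(E)=\frac{\bar G(x;E)-\overline{\bar G(x;\bar E)}}{2\pi i}$$
is therefore bounded and holomorphic in a strip around $\mathbb R$. In particular $\mathcal N$ is real analytic.

Finally, let $0<s\le1$. Shifting the contour gives
$$\Big|\int e^{-itE-sE^2}\nu_x(E)\,dE\Big|\le Cs^{-1/2}e^{-c|t|}.$$
Removing the factor $e^{-sE^2}$ changes the integral by at most $s\int E^2|\nu_x|\,dE\le s\,\mathbb E\|H\delta_0\|^2$. Taking $s=e^{-c|t|}$ proves the exponential decay in time. ∎
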